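\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,dsfont,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\F}{\mathcal F}
\newcommand{\un}{\mathds 1}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{Equiangular lines and lattices in complex quantum groups}
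\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact quantum groups of Kac type that are monoidally equivalent to $q$-deformations of $\SU(3)$, $\PSU(3)$ and $\PSU(4)$ with $q\ne1$. Their duals have property~(T), and the associated braided-commutative Yetter--Drinfeld algebras play the role of quotients of complex quantum groups by cocompact lattices. In rank two we show that a system of $n^2$ equiangular lines in $\C^n$, or SIC-POVM, is the same thing as a module C$^*$-category over $\Rep\SU_q(3)$, $q^2+1+q^{-2}=n$, with a particular fusion graph. The quantum automorphism group of every such system has the representation category of $\PSU_q(3)$, and any two systems in the same dimension are quantum isomorphic.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the existence of unitary fiber functors on the representation categories of $q$-deformed compact Lie groups. By the work of Bichon, De Rijdt and Vaes~\cite{BDV}, such functors correspond to ergodic actions of full quantum multiplicity. Neshveyev and Yamashita~\cite{NY14} extended this to a duality between unitary tensor functors and braided-commutative Yetter--Drinfeld algebras, and then used categorical Poisson boundaries to classify the fiber functors that give the classical dimensions~\cite{NY16}. At the opposite extreme are the fiber functors that give the \emph{quantum} dimensions, that is, those defining quantum groups of Kac type. Their Yetter--Drinfeld algebras carry a state invariant under the whole Drinfeld double. The double is a deformation of a complex semisimple Lie group, so these functors are the analogues of cocompact lattices.

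In rank one there are many of them. For example, $\Rep\PSU_q(2)$ is the representation category of the quantum permutation group $S_n^+$ when $(q+q^{-1})^2=n$. In higher rank the categories have property~(T) by Arano's theorem~\cite{Ar17,Ar18}, and any such functor produces a discrete quantum group with property~(T). The existence problem is stated in the introduction of the paper~\cite{VV} of Vaes and Valvekens, who obtained property~(T) quantum groups from other categories, defined by triangle presentations. The only earlier solution we know of, up to twisting, is sporadic and of type $B_2$. It comes from Jaeger's spin model on the Higman--Sims graph~\cite{Ja,Ku97} and concerns $\mathrm{SO}_q(5)$ for a single value of~$q$. In type $A$ there are Gurevich's nonstandard Hecke symmetries~\cite{Gu}, and fiber functors in positive characteristic built by C.~Jones from triangle presentations~\cite{Jo}. To our knowledge no unitary example of Kac type was known for $\SU_q(N)$ or $\PSU_q(N)$ with $N\ge3$ and $q\ne1$.

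We show that such examples exist, and that in rank two the problem contains a well-known question of quantum information theory. A SIC-POVM, or SIC, is a system of $n^2$ equiangular lines in~$\C^n$. Zauner's conjecture~\cite{Za,RBSC} asserts that one exists for every~$n$, and exact solutions are known for all $n\le15$ and in many higher dimensions~\cite{SG,ABGHM}. We prove that SICs are precisely the module C$^*$-categories over $\Rep\SU_q(3)$, $q^2+1+q^{-2}=n$, with a certain fusion graph. It follows that the quantum automorphism group of any SIC is a Kac type quantum group monoidally equivalent to $\PSU_q(3)$ (Theorem~\ref{tmain}). SICs with Heisenberg symmetry give, under a congruence condition on $n$, fiber functors on the whole of $\Rep\SU_q(3)$ (Theorem~\ref{tsu3}); for $q=\sqrt2-1$ we verify everything by hand. The phenomenon is not confined to rank two: we also construct an example for $\PSU_q(4)$ (Theorem~\ref{tsu4}).

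As a consequence we get discrete quantum groups with property~(T) that have the fusion rules of $\SU(3)$, $\PSU(3)$ and $\PSU(4)$, and we show that their von Neumann algebras are factors. We do not prove Zauner's conjecture. Our construction gives one value of $q$ for each dimension $n\ge4$ containing a SIC, hence infinitely many values if the conjecture holds. We have no examples for $N\ge5$.

\section{Preliminaries}

In this section we fix notation and recall the presentation of $\Rep\SU_q(3)$ by generators and relations. Our conventions are those of~\cite{NT,NY14}. Throughout, $0<q\le1$ and $[k]=q^{k-1}+q^{k-3}+\dots+q^{1-k}$.

\subsection{Fiber functors}\label{sfiber}

Let $\mathcal C$ be a rigid C$^*$-tensor category with simple unit and intrinsic dimension~$d$. A unitary fiber functor $\F\colon\mathcal C\to\Hilb_f$ defines a compact quantum group $G$ with $\Rep G\simeq\mathcal C$. We always have $\dim\F(U)\le d(U)$, and $G$ is of Kac type if and only if equality holds for all~$U$. In this case we say that $\F$ is \emph{of Kac type}. It is enough to check the equality for one object generating $\mathcal C$.

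We use Woronowicz's duality theorem in the following form. Suppose that $\mathcal C$ is generated by a set of objects $U$ closed under conjugation and by a set of morphisms $T$ between their tensor products. Then $\C[G]$ is the universal $*$-algebra generated by the entries of unitary matrices acting on the spaces $\F(U)$, subject to the condition that the operators $\F(T)$ are intertwiners.

We write $V$ for the fundamental representation of $\SU_q(N)$ or $\mathrm U_q(N)$. The category $\Rep\PSU_q(N)$ is the subcategory generated by $V\otimes\bar V$.

\subsection{Webs}

Let $X$ be an object of a C$^*$-tensor category, whose unit need not be simple. Let $R\colon\un\to\bar X\otimes X$ and $\bar R\colon\un\to X\otimes\bar X$ solve the conjugate equations. Given $\epsilon\colon\un\to X^{\otimes3}$, put
\begin{align*}
Y&=(\iota\otimes\iota\otimes\bar R^*)(\epsilon\otimes\iota)\colon\bar X\to X\otimes X,\\
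H&=(R^*\otimes\iota\otimes\iota)(\iota\otimes YY^*\otimes\iota)(\iota\otimes\iota\otimes\bar R)\colon\bar X\otimes X\to X\otimes\bar X.
\end{align*}
Consider the relations
\begin{gather}
R^*R=\bar R^*\bar R=[3],\qquad (R^*\otimes\iota\otimes\iota\otimes\iota)(\iota\otimes\epsilon\otimes\iota)R=\epsilon,\label{eloop}\\
Y^*Y=[2]\iota,\label{ebigon}\\
H^*H=\iota+RR^*.\label{esquare}
\end{gather}
Draw $\epsilon$ and $\epsilon^*$ as a trivalent source and sink. The second relation in~\eqref{eloop} allows us to evaluate planar diagrams made of such vertices, called \emph{webs}, up to isotopy. The other relations remove circles, bigons and squares.

\begin{theorem}[Kuperberg~\cite{Ku96}]\label{tspider}
The relations~\eqref{eloop}--\eqref{esquare} hold in $\Rep\SU_q(3)$ for $X=V$, a standard solution $(R,\bar R)$ and a suitably normalized invariant vector $\epsilon$. Webs span all morphisms between tensor products of copies of $V$ and $\bar V$. Any solution of~\eqref{eloop}--\eqref{esquare} in a C$^*$-tensor category is the image of this one under a unitary tensor functor, which is unique up to isomorphism.
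\end{theorem}

We have changed Kuperberg's sink by a sign. His theorem is stated for generic $q$, but it holds for all $q>0$. Indeed, webs span the invariants by the definition of $\SU_q(3)$. The relations reduce every web to a combination of non-elliptic ones, and the number of these is the dimension of the space of invariants.

\subsection{Graphs}\label{sgraphs}

For a set $I$, let $\Hilb_I$ be the C$^*$-tensor category of families $X=(X_{ij})_{i,j\in I}$ of finite dimensional Hilbert spaces with finitely many nonzero terms in each row and column, with $(X\otimes X')_{ik}=\bigoplus_jX_{ij}\otimes X'_{jk}$. Semisimple module C$^*$-categories with simple objects indexed by $I$ correspond to unitary tensor functors $\F$ into $\Hilb_I$~\cite{DY}. We view $X$ as a graph whose edges $\alpha\colon i\to j$ form an orthonormal basis of $X_{ij}$. Tensor products then have bases consisting of paths, and $\bar X$ has the reversed edges $\bar\alpha\colon j\to i$. The graph $\F(V)$ is called the \emph{fusion graph}.

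We say that positive weights $w_i$ make $X$ a \emph{graph of dimension $\delta$} if
$$
\sum_jw_j\dim X_{ij}=\delta w_i,\qquad\sum_iw_i\dim X_{ij}=\delta w_j.
$$
In this case the formulas
\begin{equation}\label{eR}
\bar R(1_i)=\sum_{\alpha\colon i\to j}\Big(\frac{w_j}{w_i}\Big)^{1/2}\alpha\bar\alpha,\qquad R(1_j)=\sum_{\alpha\colon i\to j}\Big(\frac{w_i}{w_j}\Big)^{1/2}\bar\alpha\alpha
\end{equation}
solve the conjugate equations, and $R^*R=\bar R^*\bar R=\delta$. We use them to define right and left partial traces, normalized by the factor $\delta^{-1}$.

If a vertex $o$ satisfies $\F(U)_{oj}=0$ for all $j\ne o$ and all $U$ in a tensor subcategory, then $U\mapsto\F(U)_{oo}$ is a unitary fiber functor on that subcategory.

\subsection{Equiangular lines}

A \emph{SIC} in $\C^n$ is a set of $n^2$ rank one projections $\Pi_a$, onto unit vectors $\psi_a$, such that
\begin{equation}\label{esic}
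\Tr(\Pi_a\Pi_b)=|(\psi_a,\psi_b)|^2=\frac{n\delta_{ab}+1}{n+1}.
\end{equation}
This Gram matrix is invertible, so the $\Pi_a$ form a basis of $M_n(\C)$. Pairing with this basis shows that $\sum_a\Pi_a=n1$.

A \emph{magic unitary} is a matrix of projections whose rows and columns sum to~$1$. The \emph{quantum automorphism group} $G_\Pi$ of a SIC is the following quantum subgroup of Wang's quantum permutation group $S_{n^2}^+$~\cite{Wa}. The algebra $\C[G_\Pi]$ is the universal $*$-algebra generated by the entries of a magic unitary $(u_{ab})$ such that the linear map
\begin{equation}\label{ecoact}
M_n(\C)\to M_n(\C)\otimes\C[G_\Pi],\qquad\Pi_a\mapsto\sum_b\Pi_b\otimes u_{ba},
\end{equation}
is multiplicative. The characters of $\C[G_\Pi]$ form the finite group of permutations of the lines that are induced by unitary operators.

\section{Equiangular lines and module categories}

In this section we identify SICs with module categories and compute their quantum automorphism groups.

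\subsection{The graph $\Gamma_n$}

Let $\Gamma_n$ have two vertices $o$ and $o'$, further vertices $a=1,\dots,n^2$, and edges
$$
\alpha_a\colon o\to a,\qquad\beta_a\colon a\to o',\qquad\gamma_m\colon o'\to o\quad(1\le m\le n).
$$
The weights $w_o=w_{o'}=1$, $w_a=1/n$ make it a graph of dimension $n$. For $n=2$ this is the graph $\mathcal D^{(6)}$ from the $\SU(3)$ $ADE$ classification at roots of unity, see~\cite{EP}. The following is our main result.

\begin{theorem}\label{tmain}
Let $n\ge3$, and let $q\in(0,1]$ be defined by $q^2+1+q^{-2}=n$.
\begin{enumerate}
\item SICs in $\C^n$, up to unitary equivalence, are in bijection with equivalence classes of $(\Rep\SU_q(3))$-module C$^*$-categories with fusion graph $\Gamma_n$.
\item For every SIC $\Pi$ in $\C^n$, the quantum group $G_\Pi$ is of Kac type and $\Rep G_\Pi$ is unitarily monoidally equivalent to $\Rep\PSU_q(3)$.
\end{enumerate}
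\end{theorem}

No symmetry of the SIC is assumed. Note that $[3]=n$ and $[2]=\sqrt{n+1}$.

\subsection{Cells}

We first write the web relations in coordinates. The resulting equations are those of Ocneanu's cell systems~\cite{EP}.

Let $X$ be a graph of dimension $[3]$, with $R$ and $\bar R$ given by~\eqref{eR}. A morphism $\epsilon\colon\un\to X^{\otimes3}$ can be written as
$$
\epsilon(1_i)=w_i^{-1}\sum W(\alpha,\beta,\gamma)\,\alpha\beta\gamma,
$$
where the sum is over closed paths based at $i$. Suppose that $\alpha\colon i\to j$. The rotation in~\eqref{eloop} sends $\alpha\beta\gamma$ to $(w_i/w_j)\beta\gamma\alpha$. So~\eqref{eloop} holds if and only if $W$ is invariant under cyclic permutations.

For $\gamma\colon k\to i$ we have $Y\bar\gamma=(w_iw_k)^{-1/2}\sum_{\alpha,\beta}W(\alpha,\beta,\gamma)\alpha\beta$. Hence~\eqref{ebigon} means that
\begin{equation}\label{ecell1}
\sum_{\alpha,\beta}W(\alpha,\beta,\gamma)\overline{W(\alpha,\beta,\gamma')}=[2]w_iw_k\delta_{\gamma\gamma'}\qquad\text{for}\ \ \gamma,\gamma'\colon k\to i.
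\end{equation}
Finally, for $\alpha\colon i\to j$ and $\alpha'\colon i\to j'$, substituting~\eqref{eR} into the definition of $H$ gives
\begin{equation}\label{ecell2}
H(\bar\alpha\alpha')=\sum(w_iw_jw_{j'}w_k)^{-1/2}\,W(\alpha,\beta,\gamma)\overline{W(\alpha',\beta',\gamma)}\,\beta\bar\beta',
\end{equation}
where the sum is over $k$ and the edges $\beta\colon j\to k$, $\beta'\colon j'\to k$, $\gamma\colon k\to i$.

\subsection{From lines to module categories and back}\label{slines}

Up to cyclic permutation, the only closed paths of length three in $\Gamma_n$ are $\alpha_a\beta_a\gamma_m$. Therefore a cyclically invariant $W$ is the same as a family of vectors $\psi_a\in\C^n$, through
$$
W(\alpha_a,\beta_a,\gamma_m)=\kappa\,\overline{\psi_a(m)},\qquad\kappa^2=\frac{\sqrt{n+1}}{n}.
$$
Let $\Pi_a$ be the matrix $\big(\psi_a(m)\overline{\psi_a(m')}\big)_{m,m'}$.

\begin{lemma}\label{lsic}
The relations~\eqref{ebigon} and~\eqref{esquare} hold if and only if $\{\Pi_a\}_a$ is a SIC.
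\end{lemma}

\begin{proof}
For the edges $\alpha_a$ and $\beta_a$, equation~\eqref{ecell1} says that $\|\psi_a\|=1$. For the edges $\gamma_m$ it says that $\sum_a\Pi_a=n1$. Both conditions hold for a SIC.

The nonzero components of $\bar X\otimes X$ are indexed by $(a,b)$, $(o',o')$ and $(o,o)$. On the first, \eqref{ecell2} gives
$$
H(\bar\alpha_a\alpha_b)=\sqrt{n+1}\,(\psi_b,\psi_a)\,\beta_a\bar\beta_b,
$$
while $RR^*$ acts by the scalar $n\delta_{ab}$. So on these components~\eqref{esquare} is exactly~\eqref{esic}. It remains to check the other two components for a SIC.

Put $c=\sqrt{(n+1)/n}$ and define $T\colon\C^{n^2}\to M_n(\C)$ by $T\delta_a=c\Pi_a$, where $M_n(\C)$ has the Hilbert--Schmidt scalar product. By~\eqref{esic} we have $T^*T=1+n^{-1}J$, with $J$ the matrix all of whose entries are $1$.

On the $(o',o')$-component we get
$$
H(\bar\beta_a\beta_a)=c\sum_{m,m'}\overline{\psi_a(m)}\psi_a(m')\,\gamma_m\bar\gamma_{m'}.
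$$
Thus $H^*H=T^*T$. As $RR^*=n^{-1}J$ on this component, \eqref{esquare} holds.

On the $(o,o)$-component, identify $\bar\gamma_m\gamma_{m'}$ with the matrix unit $e_{mm'}$ and $\alpha_a\bar\alpha_a$ with~$\delta_a$. Then~\eqref{ecell2} gives
\begin{equation}\label{eH}
H(x)=c\sum_a\Tr(\Pi_ax)\delta_a,\qquad\text{that is,}\quad H=T^*.
\end{equation}
The operator $T$ maps between spaces of equal dimension. It is isometric on the orthogonal complement of the constant vector, on which $T^*T$ has eigenvalue $n+1$. Since $\sum_a\Pi_a=n1$, the constant vector goes to a multiple of the identity matrix. Hence $TT^*=1+np$, where $p$ is the projection onto the scalar matrices. Since $R(1_o)$ is the identity matrix, $np=RR^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}(1)]
By the lemma and Theorem~\ref{tspider}, a SIC defines a unitary tensor functor $\F\colon\Rep\SU_q(3)\to\Hilb_I$ with fusion graph $\Gamma_n$.

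Conversely, let $\F$ be any such functor and $X=\F(V)$. By polar decomposition we can identify $\F(\bar V)$ with $\bar X$ in such a way that $\bar R=\sum_\alpha(\rho^{1/2}\alpha)\bar\alpha$ and $R=\sum_\alpha\bar\alpha(\rho^{-1/2}\alpha)$ for a positive invertible $\rho\in\End(X)$. By~\eqref{eloop},
$$
\sum_j\Tr\rho_{ij}=n\quad\text{for all }i,\qquad\sum_i\Tr\rho_{ij}^{-1}=n\quad\text{for all }j.
$$
At the vertex $a$ this gives $\rho_{ao'}=n$ and $\rho_{oa}=1/n$. At $o'$ and $o$ it gives $\Tr\rho_{o'o}=\Tr\rho_{o'o}^{-1}=n$, which forces $\rho_{o'o}=1$. Thus $R$ and $\bar R$ are given by~\eqref{eR}, and by the lemma $\F(\epsilon)$ comes from a SIC.

An equivalence of module categories amounts to a permutation of the vertices $a$ together with unitaries between the edge spaces that match the morphisms $\epsilon$. These permute the vectors $\psi_a$, multiply them by phases and apply a common unitary to them.
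\end{proof}

\subsection{The quantum automorphism group}

The objects $P=V\otimes\bar V$ and $Q=\bar V\otimes V$ are algebras, with products $m_P=\iota\otimes R^*\otimes\iota$ and $m_Q=\iota\otimes\bar R^*\otimes\iota$ and units $\bar R$ and $R$.

\begin{lemma}\label{lgen}
All morphisms between tensor products of copies of $P$ and $Q$ are obtained from $m_P$, $m_Q$, $R$, $\bar R$ and $H\colon Q\to P$ by taking adjoints, tensor products, compositions and linear combinations.
\end{lemma}

\begin{proof}
It suffices to consider a single web. Color its regions by $\Z/3$, so that the leftmost region has color $0$ and the color increases by one on crossing a strand $V$ from left to right. Along the boundary the colors read $0,1,0$ across a copy of $P$ and $0,2,0$ across a copy of $Q$. So no edge separating the colors $1$ and $2$ meets the boundary. If such an edge is a closed loop, insert a bigon in it using~\eqref{ebigon}.

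Now every edge between the colors $1$ and $2$ joins a source to a sink, and every vertex lies on exactly one such edge. A neighbourhood of this edge is, up to isotopy, a copy of the diagram $H$. Treat these copies as coupons. Outside the coupons, the regions of colors $1$ and $2$ are disjoint planar surfaces, separated by color $0$. Each of them is a thickened planar graph. It is therefore composed of the product and unit of $P$ or $Q$, respectively, and their adjoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}(2)]
The graph $\Gamma_n$ is graded by $\Z/3$, with $o$ the only vertex of degree zero. Hence $\F_o(U)=\F(U)_{oo}$ is a unitary fiber functor on $\Rep\PSU_q(3)$. It is of Kac type, since $\dim\F_o(P)=n^2=d(P)$. Let $G$ be the corresponding quantum group.

With the identifications made in the proof of Lemma~\ref{lsic}, $\F_o(P)$ is $\C^{n^2}$ with $\sqrt n$ times the pointwise product, and $\F_o(Q)$ is $M_n(\C)$ with the matrix product. By Lemma~\ref{lgen} and Section~\ref{sfiber}, $\C[G]$ is the universal $*$-algebra generated by unitaries $u$ and $u'$ on these spaces that preserve the products and units and are intertwined by $H$.

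The conditions on $u$ alone say that it is a magic unitary. By~\eqref{eH} we have $u'=TuT^{-1}$, so $u'$ is the map~\eqref{ecoact}. It is automatically unitary, as $u$ commutes with $T^*T=1+n^{-1}J$, and it automatically preserves $1=n^{-1}\sum_a\Pi_a$. The only remaining condition is multiplicativity of~\eqref{ecoact}. Therefore $G=G_\Pi$.
\end{proof}

Thus $G_\Pi$ is infinite, and its representation theory does not depend on the SIC. The next statement is analogous to Gromada's theorem on Hadamard matrices~\cite{Gr}.

\begin{corollary}
Any two SICs $\Pi$ and $\Pi'$ in $\C^n$, $n\ge3$, are quantum isomorphic. That is, there exist a nonzero von Neumann algebra $M$ with a faithful normal tracial state and a magic unitary $(v_{ab})$ over $M$ such that $\Pi_a\mapsto\sum_b\Pi'_b\otimes v_{ba}$ is a unital $*$-homomorphism $M_n(\C)\to M_n(\C)\otimes M$.
\end{corollary}

\begin{proof}
Take the linking algebra of the two fiber functors~\cite{BDV}. It is generated by the coefficients of unitaries that intertwine the two images of every morphism. For the objects $P$ and $Q$ this gives $v$ and the required homomorphism, exactly as above. The invariant state on the linking algebra is faithful, and it is a trace because both functors are of Kac type. Let $M$ be the closure in its GNS-representation.
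\end{proof}

\section{Examples with Heisenberg symmetry}

In this section we construct fiber functors of Kac type on $\Rep\SU_q(3)$ and on $\Rep\PSU_q(4)$.

\subsection{The simply connected case}

A unit vector $\psi\in\ell^2(\Z/n)$ is called \emph{fiducial} if its orbit under the Heisenberg group is a SIC, that is,
\begin{equation}\label{efid}
\Big|\sum_t\psi(t)\overline{\psi(t+k)}\,e^{2\pi ilt/n}\Big|^2=\frac1{n+1}\qquad\text{for all}\ \ (k,l)\ne(0,0).
\end{equation}

\begin{theorem}\label{tsu3}
Let $n\ge4$ be prime to $3$, let $\omega\in\Z/n$ satisfy $\omega^2+\omega+1=0$, and let $\psi\in\ell^2(\Z/n)$ be fiducial. For $x,y,z\in\Z/n$ put
$$
W(x,y,z)=\begin{cases}(n+1)^{1/4}\,\psi(x+y+z),&\text{if }x+\omega y+\omega^2z=0,\\0,&\text{otherwise.}\end{cases}
$$
Let $\C[G]$ be the universal $*$-algebra generated by the entries of an $n\times n$ matrix $u$ such that $u$ and $\bar u=(u_{xy}^*)$ are unitary and $u^{\otimes3}$ fixes the tensor $W$. Then $G$ is a compact quantum group of Kac type that is monoidally equivalent to $\SU_q(3)$, where $q^2+1+q^{-2}=n$.
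\end{theorem}

\begin{proof}
Take the graph with one vertex, of weight $1$, and $n$ loops. It suffices to check that $W$ satisfies the web relations. Theorem~\ref{tspider} then gives a fiber functor of Kac type, and Section~\ref{sfiber} gives the stated presentation.

A cyclic permutation multiplies $x+\omega y+\omega^2z$ by a power of $\omega$, so $W$ is cyclically invariant. The elements $1-\omega$ and $1-\omega^2$ are invertible, since their product is $3$. On the support of $W$ the pair $(x,y)$ determines $z$. For fixed $z$, the sum $x+y+z=(1-\omega)y+(1-\omega^2)z$ runs once through $\Z/n$. This proves~\eqref{ecell1}.

By~\eqref{ecell2}, the coefficient of $y\bar y'$ in $H(\bar xx')$ is $\sum_zW(x,y,z)\overline{W(x',y',z)}$. Put $k=x'-x$. The coefficient vanishes unless $y'=y-\omega^2k$, and then it equals
$$
\sqrt{n+1}\,f_k\big((1-\omega)x+(1-\omega^2)y\big),\qquad f_k(t)=\psi(t)\overline{\psi(t+(1-\omega^2)k)}.
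$$
So $H$ is a direct sum of $n$ blocks indexed by $k$, each of which is a circulant matrix up to permutations of rows and columns. The singular values of the $k$th block are $\sqrt{n+1}\,|\sum_tf_k(t)e^{2\pi ilt/n}|$ for $l\in\Z/n$. By~\eqref{efid} they are all $1$, except for $k=l=0$. There the singular value is $\sqrt{n+1}$ and the singular vector is $\sum_x\bar xx=R(1)$. This is~\eqref{esquare}.
\end{proof}

\begin{example}\label{ex7}
Let $n=7$, $\omega=2$ and $q=\sqrt2-1$. We check the fiducial vector found by Appleby~\cite{Ap}. It is proportional to
$$
\phi=(a,z,z,\bar z,z,\bar z,\bar z),\qquad a=\sqrt{2+2\sqrt2},\quad|z|=1,\quad z+\bar z=-\sqrt{1+\sqrt2}.
$$
Put $\Lambda(k,m)=\sum_t\phi(t)\overline{\phi(t+k)}\,\overline{\phi(t+m)}\phi(t+k+m)$. By Fourier transform in $l$, condition~\eqref{efid} is equivalent to $\Lambda(k,m)=\|\phi\|^4(\delta_{k0}+\delta_{m0})/8$. We have $\Lambda(k,m)=\Lambda(m,k)=\Lambda(2k,2m)=\overline{\Lambda(-k,m)}$, so four values suffice. Using $a(z+\bar z)=-2-\sqrt2$, $z^2+\bar z^2=\sqrt2-1$ and $z^4+\bar z^4=1-2\sqrt2$, we get
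\begin{align*}
\Lambda(0,0)&=a^4+6=18+8\sqrt2,\\
\Lambda(0,1)&=2a^2+5=9+4\sqrt2=\|\phi\|^4/8,\\
\Lambda(1,1)&=a^2+a(z+\bar z)+(z^2+\bar z^2)+(z^4+\bar z^4)=0,\\
\Lambda(1,2)&=1+(z^2+\bar z^2)\big(1+a(z+\bar z)\big)=0.
\end{align*}
Thus $\SU_{\sqrt2-1}(3)$ is monoidally equivalent to a quantum subgroup of $\mathrm U_7^+$ of Kac type. The theorem also applies to the exact fiducial vectors of~\cite{ABGHM} in prime dimensions of the form $k^2+3$, the largest being $19603$.
\end{example}

\subsection{An example in rank three}

\begin{theorem}\label{tsu4}
For $q+q^{-1}=\sqrt5$ the category $\Rep\PSU_q(4)$ has a unitary fiber functor of Kac type.
\end{theorem}

Here $[2]=\sqrt5$, $[3]=4$ and $[4]=3\sqrt5$. We will realize the Hecke algebras in a chain of twisted group algebras. Chains of this kind go back to Goldschmidt and Jones~\cite{GJ}, see also~\cite{Ro}. The group of order $45$ that we use was suggested by the arithmetic theory of SICs~\cite{AFK} and by the related finite quantum dilogarithms of Radchenko and Wheeler, but the proof is independent of that work.

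We begin with a criterion in the spirit of Kazhdan and Wenzl~\cite{KW}.

\begin{lemma}\label{lhecke}
Let $X$ be a graph of dimension $[N]$, and let $e\in\End(X\otimes X)$ be a projection whose left and right partial traces both equal the scalar $[N-1]/([2][N])$. Assume that $e_1=e\otimes\iota$ and $e_2=\iota\otimes e$ satisfy
\begin{equation}\label{ehecke}
e_1e_2e_1-[2]^{-2}e_1=e_2e_1e_2-[2]^{-2}e_2.
\end{equation}
Then there is a unitary tensor functor $\F\colon\Rep\mathrm U_q(N)\to\Hilb_I$ with $\F(V)=X$.
\end{lemma}

\begin{proof}
The projection onto the quantum exterior square in $V\otimes V$ has the same properties as $e$, and its translates generate $\End(V^{\otimes k})$~\cite{Ji}. So we have $*$-representations of the Hecke algebra $\mathcal H_k$ on $V^{\otimes k}$ and on $X^{\otimes k}$. Since $\mathcal H_k=\mathcal H_{k-1}+\mathcal H_{k-1}e_{k-1}\mathcal H_{k-1}$, the iterated right partial traces take the same scalar values in both representations. By symmetry so do the left ones. These traces are positive and faithful, so the two representations have the same kernel. This defines $\F$ on polynomial representations.

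The image $D$ of the determinant has left and right dimension one, that is,
$$
\sum_j(w_j/w_i)\dim D_{ij}=1,\qquad\sum_i(w_i/w_j)\dim D_{ij}=1.
$$
If $D_{ij}\ne0$, these equations give $w_j\le w_i\le w_j$. Hence $(\dim D_{ij})$ is a permutation matrix and $D$ is invertible.

Every representation has the form $U\otimes\det^{-k}$ with $U$ polynomial. The quantum determinant is central, so the flips $\det\otimes U\to U\otimes\det$ are intertwiners. They form a unitary half-braiding, which is the identity for $U=\det$. We extend $\F$ by $\F(U\otimes\det^{-k})=\F(U)\otimes D^{-k}$, using the image of this half-braiding to move powers of $D$ past the objects $\F(U)$.
\end{proof}

Put $\varpi=e^{2\pi i/3}$ and $\zeta=e^{2\pi i/5}$. For $x,y\in\FF_3^2$ write $[x,y]=x_1y_2-x_2y_1$ and $\bar x=(x_1,-x_2)$. The Weyl operators
$$
(D_x\xi)(t)=\varpi^{x_2(t+x_1)}\xi(t-x_1)
$$
on $\ell^2(\FF_3)$ satisfy $D_xD_y=\varpi^{[x,y]}D_{x+y}$.

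Let $E\subset\ell^2(\FF_3)$ be the plane of even functions. In the basis $\delta_0$, $(\delta_1+\delta_2)/\sqrt2$ the Fourier transform of $\FF_3$ acts on $E$ by $3^{-1/2}\left(\begin{smallmatrix}1&\sqrt2\\\sqrt2&-1\end{smallmatrix}\right)$. We use a real orthonormal basis of $E$ in which it becomes the Pauli matrix $\sigma_z$. In this basis the four operators $N_x=\frac12(D_x+D_{-x})|_E$, $x\ne0$, are
\begin{equation}\label{eN}
\tfrac14+\tfrac{\sqrt3}4(\sigma_z\pm\sqrt2\sigma_x),\qquad\tfrac14+\tfrac{\sqrt3}4(-\sigma_z\pm\sqrt2\sigma_y).
\end{equation}

Define positive numbers by
$$
a^2=2+\tfrac2{\sqrt5},\qquad b^2=2-\tfrac2{\sqrt5},\qquad s^2=1+\tfrac2{\sqrt5}.
$$
Then $s^2=a^2-1=3-b^2$ and $2bs=1+s^2$. Let $\chi$ be the Legendre symbol on $\Z/5$, and identify an odd function $f$ on $\Z/5$ with $(f_1,f_2)$. The Fourier transform $\hat f_l=5^{-1/2}\sum_j\zeta^{jl}f_j$ fixes $\chi$ and acts on odd functions by $iO$, where
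$$
O=\frac12\begin{pmatrix}a&b\\b&-a\end{pmatrix},\qquad O^2=1.
$$
Consider the odd functions
$$
g=(i\sqrt{a-1},\sqrt{a+1}),\qquad f=-3^{-1/2}(1+2O)g.
$$
We have $f_1=\theta g_2$ and $f_2=\theta g_1$, where $\theta=-(b+is)/\sqrt3$ has modulus one. So $f_jg_j=\lambda^2$ for all $j\ne0$, where $\lambda$ is a square root of $(s^2-ibs)/\sqrt3$, and $|\lambda|^2=|g_1g_2|$. Put
$$
\xi_j=\begin{pmatrix}f_j&\lambda\chi(j)\\\lambda\chi(j)&g_j\end{pmatrix}\in E\otimes E.
$$
Then $\xi_0=0$. For $j\ne0$ the tensor $\xi_j$ is a nonzero multiple of $\varphi_j\otimes\varphi_j$, where $\varphi_j\in E$ is the unit vector obtained by normalizing $(\lambda\chi(j),g_j)$.

\begin{lemma}\label{lflat}
The numbers $c(x,k)=\sum_{j\ne0}\zeta^{jk}(D_x\varphi_j,\varphi_j)$ satisfy $c(0,0)=4$, and $|c(x,k)|=1$ for all other $(x,k)\in\FF_3^2\times\Z/5$.
\end{lemma}

\begin{proof}
The case $x=0$ is clear. For $x\ne0$ we may replace $D_x$ by $N_x$, as $\varphi_j$ is even. Put $m=|g_1|+|g_2|$ and $z=2/m^2$. Then
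$$
(\sigma_z\varphi_j,\varphi_j)=\chi(j)z,\qquad\rho_j:=(\sigma_x\varphi_j,\varphi_j)+i(\sigma_y\varphi_j,\varphi_j)=\frac{2\bar\lambda\chi(j)g_j}{m|g_j|}.
$$
The function $\rho$ is odd, so~\eqref{eN} gives $c(x,0)=1$.

We have $\rho_2=i\rho_1$, $\rho_1^2=-2z\bar\lambda^2$ and $|\rho_1|^2=1-z^2$. The odd function $r=O\rho$ has $r_1=\rho_1(a+ib)/2$ and $r_2=-ir_1$. Since $(a+ib)^2/4=(1+2i)/\sqrt5$, for $k\ne0$ we obtain
$$
|r_k|^2=1-z^2,\qquad\re(r_k^2)=-\frac{2\chi(k)z}{\sqrt{15}}(s^2-2bs)=\frac{2\chi(k)z}{\sqrt{15}}.
$$
By~\eqref{eN}, the number $4c(x,k)$ is one of
$$
-1+\sqrt{15}\chi(k)z\pm i\sqrt{30}\re r_k,\qquad-1-\sqrt{15}\chi(k)z\pm i\sqrt{30}\im r_k.
$$
Now $30(\re r_k)^2$ and $30(\im r_k)^2$ equal $15(1-z^2)+2\sqrt{15}\chi(k)z$ and $15(1-z^2)-2\sqrt{15}\chi(k)z$, respectively. So all these numbers have modulus $4$.
\end{proof}

By a \emph{Weyl system} we mean unitaries $u_x$, $x\in\FF_3^2$, with $u_xu_y=\varpi^{[x,y]}u_{x+y}$, together with a unitary $v$ that commutes with them and satisfies $v^5=1$. It defines a projection
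\begin{equation}\label{ee}
e=\frac1{15}\sum_{x,k}\overline{c(x,k)}\,u_xv^k.
\end{equation}
Indeed, for $u_x=1\otimes D_x$ and $v=\operatorname{diag}(\zeta^j)\otimes1$ on $\ell^2(\Z/5)\otimes\ell^2(\FF_3)$, which is a faithful representation of the universal system, $e$ is the projection onto the span of the vectors $\delta_j\otimes\varphi_j$, $j\ne0$.

For $L\in\mathrm{GL}_2(\FF_3)$ with $\det L=-1$, call two Weyl systems $(u,v)$ and $(u',v')$ \emph{$L$-linked} if $v$ commutes with $u'$, $v'$ commutes with $u$, and
$$
vv'=\zeta v'v,\qquad u_xu'_y=\varpi^{-[x,Ly]}u'_yu_x.
$$

\begin{lemma}\label{llink}
There exists $L$ such that the projections $e$ and $e'$ of any two $L$-linked Weyl systems satisfy $ee'e-\frac15e=e'ee'-\frac15e'$.
\end{lemma}

\begin{proof}
Conjugation by $(\sigma_x+\sigma_y)/\sqrt2$ induces an even permutation of the operators~\eqref{eN}, and these span $\End(E)$. The group $\SL_2(\FF_3)$ induces all even permutations of the four lines in $\FF_3^2$. Using its Weil representation, we get $\tau\in\SL_2(\FF_3)$ and a unitary $C$ on $\ell^2(\FF_3)$ such that
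$$
CD_xC^*=D_{\tau x},\qquad C|_E=(\sigma_x+\sigma_y)/\sqrt2.
$$
Put $Lx=\overline{\tau x}$.

Define a unitary $S$ on $\ell^2(\FF_3)^{\otimes2}$ by $(S\eta)(t,t')=\eta(t+t',t-t')$. Then $S^*(D_x\otimes1)S=D_{\bar x}\otimes D_{\bar x}$. Let $\mathcal U$ be the tensor product of the Fourier transform of $\Z/5$ with $S$. On $\ell^2(\Z/5)\otimes\ell^2(\FF_3)^{\otimes2}$ put
\begin{gather*}
u_x=1\otimes D_x\otimes1,\qquad v=\operatorname{diag}(\zeta^j)\otimes1\otimes1,\\
u'_x=\mathcal U^*(1\otimes CD_xC^*\otimes1)\mathcal U=1\otimes D_{Lx}\otimes D_{Lx},\qquad v'=\mathcal U^*v\mathcal U.
\end{gather*}
These systems are $L$-linked, and the $45^2$ monomials $u_xv^ku'_yv'^l$ form an orthogonal basis of $M_{45}(\C)$. So this pair is universal, and it suffices to prove the identity for it.

We first show that $e$ and $e'$ have a common fixed vector, namely $\xi=\sum_j\delta_j\otimes\xi_j$. Clearly $e\xi=\xi$. On symmetric tensors in $E\otimes E$, the operator $S$ interchanges the values at $(1,0)$ and $(1,1)$ and keeps the value at $(0,0)$. It is thus the orthogonal reflection along the matrix $\sqrt3\sigma_z-1$. It fixes the off-diagonal entries and sends the diagonal entries $(f,g)$ to $\frac12(\sqrt3f+g,\,f-\sqrt3g)$. By the definition of $f$,
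$$
\tfrac i2O(\sqrt3f+g)=-ig,\qquad\tfrac i2O(f-\sqrt3g)=if.
$$
Therefore
$$
\mathcal U\xi=\sum_l\delta_l\otimes\begin{pmatrix}-ig_l&\lambda\chi(l)\\\lambda\chi(l)&if_l\end{pmatrix}=\sum_l\delta_l\otimes(C\otimes C)\xi_l,
$$
and this shows that $e'\xi=\xi$.

Next, both projections have rank $12$, and $\Tr(ee')=45(4/15)^2=16/5$. Let $B$ be the commutator pairing between the two systems, which is a nondegenerate bicharacter on $\FF_3^2\times\Z/5$. By Lemma~\ref{lflat} we have $|c|^2=1+15\delta_0$, so
$$
\Tr(ee'ee')=\frac{45}{15^4}\sum_{h,h'}|c(h)|^2|c(h')|^2B(h,h')=\frac{45}{15^4}(45+2\cdot15\cdot45+15^2)=\frac{36}{25}.
$$
On the range of $e$, the operator $ee'e$ has the eigenvector $\xi$ with eigenvalue $1$. Its other $11$ eigenvalues have sum $11/5$ and sum of squares $11/25$, so they all equal $1/5$. Thus $ee'e-\frac15e$ is $\frac45$ times the projection onto $\C\xi$. The same argument applies to $e'ee'$.
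\end{proof}

\begin{proof}[Proof of Theorem~\ref{tsu4}]
We use two graphs whose vertices are arranged in levels $i\in\Z$, with edges going from level $i$ to level $i+1$.

In the first graph, the levels $i\equiv1\pmod4$ have vertex set $\FF_3^2$, with weights $1/3$, and the other levels have one vertex, of weight $1$. The edge spaces entering and leaving the levels $i\equiv1$ are one-dimensional, and the remaining ones are $\ell^2(\FF_3)$. This graph has dimension $3$. Define $u_x^{(i)}$ on paths of length two starting at level $i$ as follows:
\begin{itemize}
\item for $i\equiv0$, by $\delta_p\mapsto\varpi^{[x,p]}\delta_{x+p}$, where $p\in\FF_3^2$ is the middle vertex;
\item for $i\equiv1$, by $\varpi^{[\bar x,p]}D_x$, where $p$ is the initial vertex;
\item for $i\equiv2$, by $D_{\bar x}\otimes D_{\bar x}$;
\item for $i\equiv3$, by $\varpi^{[\bar x,p]}D_x$, where $p$ is the final vertex.
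\end{itemize}
In each case $u_x^{(i)}u_y^{(i)}=\varpi^{[x,y]}u_{x+y}^{(i)}$, and both partial traces of $u_x^{(i)}$ vanish for $x\ne0$. On paths of length three, $u_x^{(i)}$ and $u_y^{(i+1)}$ commute up to $\varpi^{\pm[x,\bar y]}$, with a sign depending only on $i$.

In the second graph, the odd levels have vertex set $\Z/5$, with weights $5^{-1/2}$, the even levels have one vertex, of weight $1$, and all edge spaces are one-dimensional. This graph has dimension $\sqrt5$. For even $i$, let $v^{(i)}$ add $1$ to the middle vertex of a path. For odd $i$, let it multiply the path from $k$ to $k'$ by $\zeta^{k'-k}$. Consecutive operators commute up to $\zeta^{\pm1}$, and both partial traces of $(v^{(i)})^k$ vanish for $k\ne0$ in $\Z/5$.

Let $X$ be the levelwise product of the two graphs. It has dimension $3\sqrt5=[4]$ and carries the Weyl systems $(u^{(i)},v^{(i)})$. Working outwards from $i=0$, replace $u_x^{(i)}$ by $u^{(i)}_{\tau_ix}$ for a suitable $\tau_i\in\SL_2(\FF_3)$, and invert $v^{(i)}$ if necessary. Since $x\mapsto\pm\bar x$ and $L$ both have determinant $-1$, we can make all consecutive systems $L$-linked in this way.

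Define $e\in\End(X\otimes X)$ by~\eqref{ee} at every level. It satisfies~\eqref{ehecke} by Lemma~\ref{llink}, and both its partial traces equal $4/15=[3]/([2][4])$. Lemma~\ref{lhecke} gives a unitary tensor functor on $\Rep\mathrm U_q(4)$. Representations of $\PSU_q(4)$ preserve the levels, and level $0$ consists of one vertex $o$. We therefore get a unitary fiber functor $U\mapsto\F(U)_{oo}$ on $\Rep\PSU_q(4)$. It is of Kac type, because $\dim(X\otimes\bar X)_{oo}=45=[4]^2$.
\end{proof}

\section{Lattices and property (T)}

In this section $K$ is $\SU_q(N)$ or $\PSU_q(N)$, with $N\ge3$ and $0<q<1$. We fix a unitary fiber functor $\F$ of Kac type on $\Rep K$ and denote the corresponding compact quantum group by $G$. Examples are given by Theorem~\ref{tmain} for $n\ge4$, by Theorem~\ref{tsu3} and by Theorem~\ref{tsu4}.

\subsection{Invariant states}

By~\cite[Theorem~2.1 and Section~3.2]{NY14}, the functor $\F$ defines a braided-commutative Yetter--Drinfeld $K$-C$^*$-algebra $B$ on which $K$ acts ergodically. Its regular subalgebra is spanned by elements $\pi(\bar\eta\otimes T)$, where $\eta\in H_Z$, $T\in\F(Z)=\Hom(\C,\F(Z))$ and $Z\in\Rep K$. The matrix coefficient $x$ of a representation $U$ defined by $\xi,\xi'\in H_U$ acts by
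\begin{equation}\label{eaction}
x\rhd\pi(\bar\eta\otimes T)=\pi\Big(\overline{\xi\otimes\eta\otimes\overline{\rho^{-1/2}\xi'}}\otimes(\iota\otimes T\otimes\iota)\bar R_U\Big).
\end{equation}
Here $\rho$ is the Woronowicz character, and we suppress $\F$ on morphisms. The $K$-invariant state $h$ on $B$ is the projection onto the summand $Z=\un$.

\begin{proposition}
The state $h$ is invariant under the Drinfeld double of $K$. That is, $h(x\rhd b)=\varepsilon(x)h(b)$ for all $x\in\C[K]$ and all regular $b\in B$.
\end{proposition}

\begin{proof}
We may assume that $b=\pi(\bar\eta\otimes T)$ with $Z$ irreducible and nontrivial. By~\eqref{eaction} and Frobenius reciprocity, $h(x\rhd b)$ is a linear combination of the scalars
$$
\bar R_U^*\big(S(\iota\otimes T)\otimes\iota\big)\bar R_U,\qquad S\in\Hom_K(U\otimes Z,U).
$$
Since $\F$ is of Kac type, $(R_U,\bar R_U)$ remains a standard solution in $\Hilb_f$. So we may replace the right trace by the left one. The scalar then becomes $S'T$, where $S'=R_U^*(\iota\otimes S)(R_U\otimes\iota)$ lies in $\Hom_K(Z,\un)=0$.
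\end{proof}

Thus $B$ has the features of the algebra of functions on the quotient of a locally compact group by a lattice, when a maximal compact subgroup acts transitively on this quotient. The role of the lattice is played by $\hat G$.

\subsection{The von Neumann algebras}

\begin{theorem}
The discrete quantum group $\hat G$ has property~\textup{(T)}, and $L^\infty(G)$ is a $\mathrm{II}_1$ factor with property~\textup{(T)}.
\end{theorem}

\begin{proof}
The category $\Rep\SU_q(N)$ has property~(T) by~\cite{Ar17,Ar18}, and this passes to the finite index subcategory $\Rep\PSU_q(N)$~\cite{PV}. For $G$ of Kac type, property~(T) of $\Rep G$ is equivalent to that of $\hat G$~\cite{Ar18,PV}. If $L^\infty(G)$ is an infinite dimensional factor, then by~\cite{Fi} property~(T) of $\hat G$ is equivalent to property~(T) of this factor. So it remains to prove factoriality.

Consider $L^2(G)$ as a representation of $G$ by right translations. Let $U=(u_{ij})$ be a finite dimensional unitary representation, with basis $\{\xi_i\}_i$. The formula
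$$
c_U(b\otimes\xi_j)=\sum_{i,k}\xi_i\otimes u_{ki}^*bu_{kj}
$$
defines the half-braiding $c_U\colon L^2(G)\otimes H_U\to H_U\otimes L^2(G)$ associated with the adjoint action. It is $G$-equivariant, and it is unitary because $G$ is of Kac type.

Suppose that $b\ne0$ is a central element of $L^\infty(G)$ with trace zero, and let $p$ be the projection onto $\C b\subset L^2(G)$. Let $T$ be the orthogonal projection of $p$, in the Hilbert--Schmidt space, onto the subspace of $G$-equivariant operators. Then $T$ is self-adjoint and $T1=0$. Also $T\ne0$, since the isotypic projections of $L^2(G)$ have finite rank and sum to~$1$.

Using the normalized trace on $B(H_U)$, the maps $J_0(A)=1\otimes A$ and $J_1(A)=c_U(A\otimes1)c_U^*$ are isometries for the Hilbert--Schmidt norms. Centrality of $b$ gives $J_1(p)=J_0(p)$. The operator $J_0^*J_1(T)=(\tr\otimes\iota)J_1(T)$ is equivariant, again because $G$ is of Kac type. Hence
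$$
(J_1T,J_0T)=(J_1T,J_0p)=(J_1T,J_1p)=(T,p)=\|T\|_2^2,
$$
and so $J_1T=J_0T$. This holds for all $U$. An eigenspace $Z$ of $T$ with nonzero eigenvalue is therefore a nonzero finite dimensional representation of $G$, without invariant vectors, that carries a unitary half-braiding.

The category generated by $Z$ in the Drinfeld center of $\Rep G\simeq\Rep K$ is rigid and unitarily braided. It is thus amenable by~\cite[Theorem~5.31]{LR}, so its intrinsic dimension is the smallest of its dimension functions~\cite[Section~2.7]{NT}. In particular, the quantum dimension of $Z$ as a representation of $K$ does not exceed its classical dimension. Since $q\ne1$, this forces $Z$ to be a multiple of the trivial representation, which is a contradiction.
\end{proof}

In particular, every SIC in dimension $n\ge4$ gives a $\mathrm{II}_1$ factor $L^\infty(G_\Pi)$ with property~(T). By Example~\ref{ex7}, the coamenable quantum group $\SU_{\sqrt2-1}(3)$ is monoidally equivalent to a quantum group whose dual has property~(T).

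We end with a problem. For odd $N$ and integral $q^2+q^{-2}$, the integers $[N]$ and $[N-1]/[2]$ are the dimension and the rank of the higher rank SICs predicted in~\cite{AFK} from Stark units of real quadratic fields. They are also the values that a Heisenberg-invariant projection $e$ in Lemma~\ref{lhecke} would require. We therefore expect that $\Rep\PSU_q(N)$ has fiber functors of Kac type for every $N$ and infinitely many $q$, but we have not proved this.

\end{document}
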